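\documentclass[letterpaper,11pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}
\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{example}[proposition]{Example}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\cc}{\mathfrak{c}}

\begin{document}
\title[Stationary vertex models and KPZ exponents]{Stationary stochastic vertex models and Kardar-Parisi-Zhang exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
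We consider stochastic vertex models with finitely many states per edge which preserve a product measure. We assume neither a Yang-Baxter equation nor any form of monotonicity. Whenever the flux has nonzero curvature, we show that the stationary height function obeys the Kardar-Parisi-Zhang scaling: at distance $n$ along the characteristic its variance is of order $n^{2/3}$, it becomes Gaussian outside a window of width $n^{2/3}$, and one of its tails decays with the exponent $3/2$. We prove the same for finite range lattice gases in continuous time with product invariant measures, including non-attractive ones. The proof rests on an inequality between quadratic forms at a single vertex.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Overview}

Stochastic vertex models supply many of the examples in which the predictions for the Kardar-Parisi-Zhang (KPZ) universality class can be verified. Bufetov, Mucciconi, and Petrov \cite{BMP} realized three such models as marginals of random fields of Young diagrams, and obtained Fredholm determinants for their height functions under stationary boundary conditions. Formulas of this type originate in the Yang-Baxter equation. Their asymptotic analysis yields height fluctuations of order $n^{1/3}$ and correlations on the scale $n^{2/3}$, see \cite{Agg18}, \cite{IMS}.

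The physical prediction \cite{vBKS}, \cite{KPZ} makes no reference to integrability. It says that the exponents $1/3$ and $2/3$ govern every one-dimensional system with local noisy dynamics, one conserved quantity, and a curved flux. The available proofs use exact formulas, monotone couplings, or a comparison with a system having one of these structures (we review them in Section \ref{sub:existing}). A general vertex model offers none of these tools.

In this paper we establish the predicted exponents assuming only that the model has finitely many states per edge, is irreducible, and preserves a product measure. Our results are the following.
\begin{itemize}
\item For every such vertex model with nonzero curvature of the flux, we determine the variance of the stationary height function up to constant factors, in all directions.
\item We give upper and lower bounds of the form $\exp(-\mathrm{const}\cdot s^{3/2})$ for one tail of the height function.
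\item We prove the same statements for finite range lattice gases in continuous time, such as exclusion processes with speed change.
\item We obtain an approximate product formula for the exponential moments of the height function, and a localization estimate which replaces the usual bounds on second class particles.
\end{itemize}
To our knowledge, the exponent $1/3$ has not been established before for any non-attractive system which lacks an exact solution. We do not identify the limit law. We also do not treat non-stationary boundary conditions or unbounded occupation numbers; in particular, the higher spin and ${}_4\phi_3$ models of \cite{BMP} lie outside our assumptions.

\subsection{Height fluctuations in vertex models}

Let each vertical edge of the quadrant carry at most $I$ arrows, and each horizontal edge at most $J$. A vertex which receives $i_1$ arrows from below and $j_1$ from the left sends $i_2$ arrows up and $j_2$ to the right with probability $L(i_1,j_1;i_2,j_2)$. For now assume that this weight is positive exactly when $i_1+j_1=i_2+j_2$ (Definition \ref{def:weights} requires less). Our one structural assumption is that
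\begin{equation}\label{eq:stationarity}
\sum_{i_1,j_1}p(i_1)\,r(j_1)\,L(i_1,j_1;i_2,j_2)=p(i_2)\,r(j_2)
\end{equation}
for some strictly positive probability distributions $p$ and $r$. Every pair $(p,r)$ admits such weights, see Example \ref{ex:resampling}.

Let the numbers of arrows entering the quadrant be independent, with law $p$ on the bottom boundary and law $r$ on the left one. The height function $h(m,n)$ is the number of arrows leaving the rectangle $[1,m]\times[1,n]$ through its top side, minus the number entering through its left side, centered to have mean zero. Let $\chi_1,\kappa_1$ be the variance and the third central moment of $p$, and let $\chi_2,\kappa_2$ be those of $r$. Set
\begin{equation}\label{eq:d_and_c}
d=d(m,n):=\chi_1m-\chi_2n,\qquad \cc:=\chi_2\kappa_1-\chi_1\kappa_2 .
\end{equation}
The line $d=0$ is the characteristic, and $-\cc/\chi_1^3$ is the second derivative of the flux.

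\begin{theorem}[Theorem \ref{thm:main} in the text]\label{thm:intro_main}
Assume that $\cc\neq0$.
\begin{enumerate}[label=\textbf{\arabic*.}]
\item There exists $C$ such that for all $m\ge0$ and $n\ge C$,
\[
C^{-1}\bigl(|d|+n^{2/3}\bigr)\le\Var h(m,n)\le C\bigl(|d|+n^{2/3}\bigr).
\]
\item For every $R>0$ there exists $C$ such that for $n\ge C$, $|d|\le Rn^{2/3}$, and $1\le s\le n^{2/3}/C$,
\[
e^{-Cs^{3/2}}\le\Prob\bigl(\sgn(\cc)\,h(m,n)\ge s\,n^{1/3}\bigr)\le Ce^{-s^{3/2}/C}.
\]
\item If $n\to\infty$ and $|d|/n^{2/3}\to\infty$, then $h(m,n)/\sqrt{|d|}$ converges in distribution to a standard Gaussian.
\end{enumerate}
\end{theorem}

Thus, on the characteristic the variables $h/n^{1/3}$ are tight, and none of their limit points is Gaussian. The tail exponent $3/2$ is that of the Baik-Rains distribution \cite{BR}, which is the conjectural limit.

\subsection{Lattice gases}

The same question is classical in continuous time. Consider a translation invariant, finite range, conservative particle system on $\mathbb Z$ with at most $I$ particles per site. Assume that each possible jump by one step to the right has positive rate, and that the system is started from an invariant product measure of full support and density $\rho$. Let $\Phi$ be the flux, $v=\Phi'(\rho)$, and let $H(x,t)$ be the centered height function. Precise definitions are in Section \ref{sub:gas_def}.

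\begin{theorem}[Theorem \ref{thm:gas} in the text]
If $\Phi''(\rho)\ne0$, then all statements of Theorem \ref{thm:intro_main} hold for $H(x,t)$, with $n$ replaced by $t$ and $d$ replaced by a positive multiple of $x-vt$. In particular, $\Var H(\lfloor vt\rfloor,t)$ is of order $t^{2/3}$.
\end{theorem}

The curvature assumption cannot be dropped: for the symmetric simple exclusion process this variance is of order $t^{1/2}$.

\subsection{Exponential moments and innovations}

Let us outline the method for $\cc>0$. Reveal the edges of a row from left to right, and record how each new edge changes the conditional expectation of $e^{\theta h}$. We call these changes \emph{innovations}. Each vertex transforms the innovations of its two incoming edges into those of its two outgoing edges, by a contraction followed by a twist with $e^{\pm\theta a}$, where $a$ is a centered occupation number. A crude estimate lets the twist increase the mean square of the innovations by a factor $1+O(\theta)$ per row. We construct norms in which this factor is $1+O(\theta^3)$. The natural size of $h$ is then $\theta^{-1}=n^{1/3}$.

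The construction is a finite-dimensional problem. The contraction damps all functions of the two edges except the functions of the total number of arrows. Among the latter, a suitable choice of norms damps everything except polynomials of degree at most two. The quadratic polynomial is damped at a rate proportional to $\theta\cc$, and this is where the curvature enters. On the linear polynomial the terms of orders $\theta$ and $\theta^2$ cancel.

Two ideas from the theory of partial differential equations guided this construction. One is Kato's smoothing identity \cite{Kato}: solutions of $\partial_tu=-\partial_h^3u$ satisfy
\[
\frac{d}{dt}\int e^{2\theta h}u^2\,dh=-6\theta\int e^{2\theta h}(\partial_hu)^2\,dh+8\theta^3\int e^{2\theta h}u^2\,dh .
\]
Our innovations play the role of $u$. The other is to weight an entropy inequality by a function of the height, as De Lellis, Otto, and Westdickenberg \cite{DOW} do for the Burgers equation. No result of these papers is used below.

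\subsection{Notation}

We write $\|X\|_2=(\E X^2)^{1/2}$ and $x_+=\max(x,0)$. The letters $c,C$ denote positive constants whose values may change from line to line. We use Hoeffding's bound: if $\E X=0$ and $|X|\le M$, then $1\le\E e^{\theta X}\le e^{M^2\theta^2/2}$ for all real $\theta$.

\subsection{Outline}

In Section \ref{sec:models} we define the models and discuss earlier results. In Section \ref{sec:local} we prove the inequality at a single vertex. In Section \ref{sec:innovations} we sum it over a rectangle and estimate exponential moments. In Section \ref{sec:fluct} we derive the fluctuation bounds, and in Section \ref{sec:gas} we pass to continuous time.

\section{Stationary stochastic vertex models}\label{sec:models}

\subsection{Vertex weights and the height function}

For the application to lattice gases we allow an edge to carry more information than its number of arrows. Let $\mathcal A$ and $\mathcal B$ be finite sets of states of vertical and horizontal edges. Each state has a number of arrows, denoted by $|\cdot|$. We assume that $|\cdot|$ maps $\mathcal A$ onto $\{0,\ldots,I\}$ and $\mathcal B$ onto $\{0,\ldots,J\}$, where $I,J\ge1$. Fix strictly positive probability distributions $p$ on $\mathcal A$ and $r$ on $\mathcal B$.

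\begin{definition}\label{def:weights}
A stochastic matrix $L(i_1,j_1;i_2,j_2)$ on $\mathcal A\times\mathcal B$ is a system of \emph{stationary vertex weights} if:
\begin{enumerate}[label=\textbf{\arabic*.}]
\item (Arrow preservation) It vanishes unless $|i_1|+|j_1|=|i_2|+|j_2|$.
\item (Stationarity) It satisfies \eqref{eq:stationarity}.
\item (Irreducibility) Call two inputs $(i_1,j_1)$ \emph{adjacent} if some output has positive probability from both. Any two inputs with the same total number of arrows are joined by a chain of adjacent inputs.
\end{enumerate}
\end{definition}

Let $a(i)$ and $b(j)$ be $|i|$ and $|j|$ minus their means under $p$ and $r$. Define
\[
\Lambda_1(\theta):=\log\sum_ip(i)e^{\theta a(i)},\qquad\Lambda_2(\theta):=\log\sum_jr(j)e^{\theta b(j)},
\]
so that $\chi_k=\Lambda_k''(0)>0$ and $\kappa_k=\Lambda_k'''(0)$. We keep the notation \eqref{eq:d_and_c}. By arrow preservation, \eqref{eq:stationarity} remains true when $p$ and $r$ are both tilted by $e^{\theta|\cdot|}$. The flux is the horizontal density of arrows as a function of the vertical one in this family. Its first two derivatives at $\theta=0$ are $\chi_2/\chi_1$ and $-\cc/\chi_1^3$.

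\begin{definition}
Let $i(x,0)$, $x\ge1$, and $j(0,y)$, $y\ge1$, be independent with laws $p$ and $r$, respectively. At each vertex $(x,y)\in\mathbb Z_{\ge1}^2$, use an independent uniform random variable to sample the output $(i(x,y),j(x,y))$ from the input $(i(x,y-1),j(x-1,y))$ according to $L$. Write $a(x,y):=a(i(x,y))$ and $b(x,y):=b(j(x,y))$. The \emph{height function} on $\mathbb Z_{\ge0}^2$ is defined by $h(0,0)=0$ and
\begin{equation}\label{eq:height}
h(x,y)-h(x-1,y)=a(x,y),\qquad h(x,y-1)-h(x,y)=b(x,y).
\end{equation}
These relations are consistent by arrow preservation.
\end{definition}

Attach $i(x,y)$ to the step $(x-1,y)\to(x,y)$, and $j(x,y)$ to the step $(x,y)\to(x,y-1)$.

\begin{lemma}[Burke property]\label{lem:burke}
The variables attached to the steps of any down-right path in $\mathbb Z_{\ge0}^2$ are independent, with laws $p$ and $r$, respectively.
\end{lemma}
\begin{proof}
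Extend the path so that it joins the two axes. The claim holds for the path running along the axes. By \eqref{eq:stationarity}, it is preserved when the input of a vertex is replaced by its output, and every path is reached by such moves.
\end{proof}

In particular, $\E h(m,n)=0$.

\subsection{Examples}

\begin{example}
For $\mathcal A=\mathcal B=\{0,1\}$ we obtain the stochastic six vertex model \cite{GS}. If $p$ and $r$ are Bernoulli with means $\rho_1$ and $\rho_2$, then $\cc=2\chi_1\chi_2(\rho_2-\rho_1)$.
\end{example}

\begin{example}\label{ex:resampling}
For any $p$ and $r$, let the output be sampled from $p\otimes r$ conditioned on the total number of arrows. These weights satisfy Definition \ref{def:weights}. More generally, for each value of the total one may use any positive stochastic matrix preserving this conditional law.

For instance, take $p=(\frac49,\frac19,\frac49)$ and $r=(\frac23,\frac13)$. Then $\cc=-\chi_1\kappa_2\neq0$. Under conditional resampling, an arrow exits to the right with probability $\frac23$ if one arrow enters the vertex, and with probability $\frac19$ if two arrows enter. Hence this model is not attractive.
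\end{example}

\subsection{Existing results on stationary fluctuations}\label{sub:existing}

The sharpest results come from exact formulas. Convergence to the Baik-Rains distribution was proved for TASEP in \cite{FS}, for ASEP and the stochastic six vertex model in \cite{Agg18}, and for the higher spin model in \cite{IMS}. For ASEP and the six vertex model even the convergence to the KPZ fixed point is known \cite{ACH}. Gaussian fluctuations of ASEP away from the characteristic go back to \cite{FF}.

A second approach finds the exponents by couplings. It was introduced by Cator and Groeneboom \cite{CG}, developed in \cite{BCS}, and applied to ASEP in \cite{BS}. It extends to attractive systems satisfying a microscopic concavity condition \cite{BKS}. An exponential identity of Rains \cite{Rains} and Emrah, Janjigian, and Sepp\"al\"ainen \cite{EJS} upgrades it to tail bounds; see \cite{LNS} for interacting diffusions with convex potentials and \cite{LS} for the six vertex model. All these arguments use monotonicity. We borrow their overall plan, which is to combine a variance identity with a localization estimate. The main term in our formula \eqref{eq:mgf} is the one appearing in the exponential identity.

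A third approach is based on resolvent estimates \cite{LQSY}. It transfers the KPZ exponent, in the sense of Laplace transforms, between finite range exclusion processes with constant rates \cite{QV07}. For general lattice gases with Bernoulli invariant measures and curved flux, it places the diffusivity between $t^{1/4}$ and $t^{1/2}$ in the same sense \cite{QV13}, while the predicted order is $t^{1/3}$. Finally, large classes of systems are known to approximate the KPZ equation when the asymmetry tends to zero \cite{GJ}. This does not determine the exponents of any fixed system.

\section{A local inequality}\label{sec:local}

\subsection{Quadratic forms at a vertex}

Let $\langle\cdot\rangle$ and $\|\cdot\|$ denote the mean and the $L^2$ norm with respect to $p\otimes r$. Every function on $\mathcal A\times\mathcal B$ has a unique orthogonal decomposition
\begin{equation}\label{eq:hoeffding}
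\varphi(i,j)=\langle\varphi\rangle+\varphi_1(i)+\varphi_2(j)+\varphi_{12}(i,j),
\end{equation}
where each of the last three terms has mean zero in each of its variables. Let $\varphi'=T\varphi$ be the conditional expectation of $\varphi(\mathrm{input})$ given the output, when the input has law $p\otimes r$:
\[
\varphi'(i_2,j_2):=\frac{1}{p(i_2)r(j_2)}\sum_{i_1,j_1}p(i_1)r(j_1)L(i_1,j_1;i_2,j_2)\,\varphi(i_1,j_1).
\]
We write $\varphi_1',\varphi_2',\varphi_{12}'$ for the components of $\varphi'$.

Call a function \emph{conserved} if it depends only on $a+b$. For conserved $\psi$ and any $\varphi$ we have
\begin{equation}\label{eq:conserved}
T\psi=\psi,\qquad\langle\psi\,T\varphi\rangle=\langle\psi\varphi\rangle .
\end{equation}
The form $Q_0(\varphi):=\|\varphi\|^2-\|\varphi'\|^2$ is the mean conditional variance of $\varphi(\mathrm{input})$ given the output. It is nonnegative, and it vanishes if and only if $\varphi$ takes equal values at adjacent inputs. By irreducibility, this means that $\varphi$ is conserved.

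Let $\Pi_1$ be the orthogonal projection, acting in the variable $i$, which removes the component along $a$. Define $\Pi_2$ similarly using $j$ and $b$. Given $A,\theta>0$, introduce the following quadratic forms on mean zero functions on $\mathcal A$ and $\mathcal B$, respectively:
\begin{equation}\label{eq:N}
N_1(\psi):=\langle e^{\theta a}\psi^2\rangle+A\theta\|\Pi_1\psi\|^2,\qquad
N_2(\psi):=\langle e^{\theta b}\psi^2\rangle-A\theta\|\Pi_2\psi\|^2 .
\end{equation}
Set
\begin{equation}\label{eq:VW}
\begin{split}
\mathcal V(\varphi)&:=\sum_jr(j)\,e^{2\theta b(j)}\,N_1\bigl(\varphi_1+\varphi_{12}(\cdot,j)\bigr),\\
\mathcal W(\varphi)&:=\sum_ip(i)\,e^{2\theta a(i)}\,N_2\bigl(\varphi_2+\varphi_{12}(i,\cdot)\bigr).
\end{split}
\end{equation}

\begin{proposition}\label{prop:local}
Assume that $\cc>0$. There exist $A$ and $M$ with the following property. If
\begin{equation}\label{eq:range}
0<\theta\le1/M,\qquad\theta^2\le\tau\le\theta/M,
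\end{equation}
then $\frac12\|\psi\|^2\le N_k(\psi)\le2\|\psi\|^2$ for $k=1,2$, and every $\varphi$ satisfies
\begin{equation}\label{eq:local}
N_1(\varphi_1')+e^{\tau\chi_1}\,\mathcal W(\varphi')\le N_2(\varphi_2)+e^{\tau\chi_2+\delta}\,\mathcal V(\varphi)
\end{equation}
with $\delta=M\tau^2/\theta$.
\end{proposition}

\subsection{Proof of the local inequality}

We use the following standard fact, known as Finsler's lemma.

\begin{lemma}\label{lem:finsler}
Let $X\ge0$ and $Y$ be quadratic forms on a finite-dimensional space. If $Y(\varphi)>0$ for all nonzero $\varphi$ with $X(\varphi)=0$, then $BX+Y$ is positive definite for all large $B$.
\end{lemma}
\begin{proof}
On the unit sphere, $X$ has a positive lower bound on the compact set $\{Y\le0\}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local}]
Once $A$ is fixed, the bounds on $N_k$ hold for small $\theta$. Adding a constant to $\varphi$ does not affect \eqref{eq:local}, so assume that $\langle\varphi\rangle=0$. Consider
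\[
Q(\varphi):=N_2(\varphi_2)+e^{\tau\chi_2}\mathcal V(\varphi)-N_1(\varphi_1')-e^{\tau\chi_1}\mathcal W(\varphi').
\]

\medskip\noindent\textbf{Step 1 (Expansion).}
The coefficients of $Q$ are analytic in $(\theta,\tau)$, and $Q=Q_0$ at $\theta=\tau=0$. Since $\theta^2\le\tau$, we can write
\begin{equation}\label{eq:expansion}
Q=Q_0+\theta\,(\mathcal K+A\mathcal P)+Q_2,
\end{equation}
where $\mathcal K$ and $\mathcal P$ do not depend on $A,\theta,\tau$, and the coefficients of $Q_2$ are $O(\tau)$.

Let us compute $\mathcal K$. For $A=0$, the coefficient of $\theta$ in $N_2(\varphi_2)+\mathcal V(\varphi)$ equals
\[
\langle b\varphi_2^2\rangle+\langle(a+2b)(\varphi_1+\varphi_{12})^2\rangle
=\langle a\varphi_1^2\rangle+\langle b\varphi_2^2\rangle+4\langle b\varphi_1\varphi_{12}\rangle+\langle(a+2b)\varphi_{12}^2\rangle .
\]
On the other hand,
\[
\langle(a+b)\varphi^2\rangle=\langle a\varphi_1^2\rangle+\langle b\varphi_2^2\rangle+2\langle(b\varphi_1+a\varphi_2)\varphi_{12}\rangle+\langle(a+b)\varphi_{12}^2\rangle .
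\]
Put $D(\varphi):=\langle(b\varphi_1-a\varphi_2)\varphi_{12}\rangle$. Then the coefficient in question is $\langle(a+b)\varphi^2\rangle+2D(\varphi)+\langle b\varphi_{12}^2\rangle$. The same computation with the two variables exchanged applies to $N_1(\varphi_1')+\mathcal W(\varphi')$, and the exchange reverses the sign of $D$. Therefore,
\begin{equation}\label{eq:K}
\mathcal K(\varphi)=\langle(a+b)(\varphi^2-\varphi'^2)\rangle+2D(\varphi)+2D(\varphi')+\langle b\varphi_{12}^2\rangle-\langle a\varphi_{12}'^2\rangle .
\end{equation}
Next, put $G(\varphi):=\|\Pi_1\varphi_1\|^2-\|\Pi_2\varphi_2\|^2$. By the orthogonality in \eqref{eq:hoeffding},
\begin{equation}\label{eq:P}
\mathcal P(\varphi)=G(\varphi)-G(\varphi')+\|\Pi_1\varphi_{12}\|^2+\|\Pi_2\varphi_{12}'\|^2 .
\end{equation}

\medskip\noindent\textbf{Step 2 (Invariance).}
The forms $Q_0,\mathcal K,\mathcal P$ do not change when a multiple $u(a+b)$ is added to $\varphi$. Indeed, the same function is added to $\varphi'$. The components $\varphi_{12}$, $\Pi_1\varphi_1$, $\Pi_2\varphi_2$ and the combination $b\varphi_1-a\varphi_2$ are unchanged, and likewise for $\varphi'$. The terms $\langle\varphi^2-\varphi'^2\rangle$ and $\langle(a+b)(\varphi^2-\varphi'^2)\rangle$ are unchanged by \eqref{eq:conserved}. Thus these three forms are defined on the quotient of the space of all functions by the span of $1$ and $a+b$.

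\medskip\noindent\textbf{Step 3 (Positivity on the quotient).}
Let $\varphi=F(|i|+|j|)$ be conserved. Then $\varphi'=\varphi$, and \eqref{eq:P} gives
\[
\mathcal P(\varphi)=\|\Pi_1\varphi_{12}\|^2+\|\Pi_2\varphi_{12}\|^2\ge0 .
\]
If this vanishes, then $\varphi_{12}=w\,ab$ for some constant $w$. Taking a difference in each variable, we get $F(k+2)-2F(k+1)+F(k)=w$ for $0\le k\le I+J-2$. Hence, in the quotient, $\varphi$ is a multiple of $(a+b)^2$. For $\varphi=(a+b)^2-\chi_1-\chi_2$ we have
\[
\varphi_1=a^2-\chi_1,\qquad\varphi_2=b^2-\chi_2,\qquad\varphi_{12}=2ab .
\]
So $D(\varphi)=2\cc$ and $\langle(b-a)\varphi_{12}^2\rangle=-4\cc$, and \eqref{eq:K} gives
\begin{equation}\label{eq:curvature}
\mathcal K\bigl((a+b)^2\bigr)=4\cc>0 .
\end{equation}
By Lemma \ref{lem:finsler}, we can fix $A>0$ such that $\mathcal K+A\mathcal P$ is positive definite on the conserved functions in the quotient. These functions form the kernel of $Q_0$. Applying the lemma again, we find $B$ such that $BQ_0+\mathcal K+A\mathcal P$ is positive definite on the whole quotient.

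\medskip\noindent\textbf{Step 4 (The linear function).}
Directly from the definitions,
\[
Q(a+b)=\langle a^2e^{\theta a}\rangle\bigl(e^{\tau\chi_2+\Lambda_2(2\theta)}-1\bigr)-\langle b^2e^{\theta b}\rangle\bigl(e^{\tau\chi_1+\Lambda_1(2\theta)}-1\bigr).
\]
Each of the two products equals $\chi_1\chi_2(\tau+2\theta^2)+O(\theta^3+\theta\tau+\tau^2)$. By Step 2 and \eqref{eq:range},
\begin{equation}\label{eq:linear}
Q_2(a+b)=Q(a+b)=O(\theta\tau).
\end{equation}

\medskip\noindent\textbf{Step 5 (Conclusion).}
Write $\varphi=u(a+b)+\varrho$, where $u=\langle a\varphi\rangle/\chi_1$. Then $\langle\varrho\rangle=\langle a\varrho\rangle=0$, and these two conditions define a complement to the span of $1$ and $a+b$. For $\theta\le1/B$, Steps 2 and 3 give
\[
Q_0(\varphi)+\theta(\mathcal K+A\mathcal P)(\varphi)\ge\theta\,(BQ_0+\mathcal K+A\mathcal P)(\varrho)\ge c\,\theta\|\varrho\|^2 .
\]
Together with \eqref{eq:expansion} and \eqref{eq:linear}, this implies
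\[
Q(\varphi)\ge c\,\theta\|\varrho\|^2-C\tau\bigl(\|\varrho\|^2+|u|\,\|\varrho\|\bigr)-C\theta\tau u^2\ge-C\,\frac{\tau^2}{\theta}\,u^2 .
\]
In the last inequality we took $M$ in \eqref{eq:range} large, completed the square, and used $\theta\tau\le\tau^2/\theta$. Finally, $u^2\le\|\varphi_1\|^2/\chi_1\le C\mathcal V(\varphi)$. Since $1+\delta\le e^\delta$, we obtain \eqref{eq:local} after increasing $M$.
\end{proof}

\subsection{Regular models}

To pass to continuous time we need to track how the constants depend on the model. The next definition lists all the quantitative information used in Sections \ref{sec:innovations} and \ref{sec:fluct}.

\begin{definition}\label{def:regular}
Let $0<\epsilon\le1\le M$. A stationary vertex model is \emph{$(\epsilon,M)$-regular} if:
\begin{enumerate}[label=\textbf{\arabic*.}]
\item $|a|,|b|\le M$ and $\chi_1,\chi_2\ge1/M$.
\item $\epsilon\theta^3/M\le\chi_2\Lambda_1(\theta)-\chi_1\Lambda_2(\theta)\le M\epsilon\theta^3$ for $0<\theta\le1/M$.
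\item For all $\theta,\tau$ as in \eqref{eq:range} there are quadratic forms $N_1,N_2$, lying between $\frac12\|\cdot\|^2$ and $2\|\cdot\|^2$, such that \eqref{eq:local} holds with $\delta=M\epsilon\tau^2/\theta$ and with $\mathcal V,\mathcal W$ given by \eqref{eq:VW}.
\end{enumerate}
\end{definition}

We have $\chi_2\Lambda_1(\theta)-\chi_1\Lambda_2(\theta)=\cc\,\theta^3/6+O(\theta^4)$. Together with Proposition \ref{prop:local}, this shows that every model with $\cc>0$ is $(1,M)$-regular for some $M$.

\section{Innovations and exponential moments}\label{sec:innovations}

In this section the model is $(\epsilon,M)$-regular, and the constants $c,C$ depend only on $M$. We write $t:=\epsilon n$. We call a pair $(\theta,\tau)$ \emph{admissible} if
\begin{equation}\label{eq:admissible}
0<\theta\le1/M,\qquad4M^3\theta^2\le\tau\le\theta/M .
\end{equation}
Note that this implies $M^2\theta^2\le\tau\chi_2/4$.

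\subsection{The field of innovations}

Fix an admissible pair. Put $Z(x,y):=e^{\theta h(x,y)}$, and let $\mathcal R(x,y)$ be the $\sigma$-algebra generated by $i(1,y),\ldots,i(x,y)$.

\begin{definition}
The vertical and horizontal \emph{innovations} are the random functions
\begin{align*}
V_{x,y}(i)&:=\E\bigl[Z(x-1,y)\mid\mathcal R(x-1,y),\,i(x,y)=i\bigr]-\E\bigl[Z(x-1,y)\mid\mathcal R(x-1,y)\bigr],\\
W_{x,y}(j)&:=\E\bigl[Z(x,y)\mid\mathcal R(x,y),\,j(x,y)=j\bigr]-\E\bigl[Z(x,y)\mid\mathcal R(x,y)\bigr].
\end{align*}
By Lemma \ref{lem:burke}, they have mean zero under $p$ and $r$, respectively. Set
\[
\mathsf v(x,y):=\E N_1(V_{x,y}),\qquad\mathsf w(x,y):=\E N_2(W_{x,y}).
\]
\end{definition}

\begin{lemma}\label{lem:recursion}
For all $x,y\ge1$ we have
\[
\mathsf v(x,y)+e^{\tau\chi_1}\mathsf w(x,y)\le\mathsf w(x-1,y)+e^{\tau\chi_2+\delta}\,\mathsf v(x,y-1).
\]
\end{lemma}
\begin{proof}
Abbreviate $\mathcal R=\mathcal R(x-1,y)$ and $Z=Z(x-1,y)$. Let $(i_1,j_1)$ and $(i_2,j_2)$ be the input and the output of the vertex $(x,y)$. Consider the $\mathcal R$-measurable random function
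\[
\varphi(i,j):=\E[Z\mid\mathcal R,\ i_1=i,\ j_1=j].
\]
By Lemma \ref{lem:burke}, the input has law $p\otimes r$ and is independent of $\mathcal R$. The output is obtained from it using a uniform variable which is independent of $Z$, $\mathcal R$, and the input. Hence
\[
\E[Z\mid\mathcal R,\ i_2=i,\ j_2=j]=\varphi'(i,j).
\]
Averaging over one variable and using $Z(x,y)=e^{\theta a(i_2)}Z$, we find that
\[
W_{x-1,y}=\varphi_2,\qquad V_{x,y}=\varphi_1',\qquad W_{x,y}=e^{\theta a(i_2)}\bigl(\varphi_2'+\varphi_{12}'(i_2,\cdot)\bigr).
\]
So the expectations of $N_2(\varphi_2)$, $N_1(\varphi_1')$, and $\mathcal W(\varphi')$ are $\mathsf w(x-1,y)$, $\mathsf v(x,y)$, and $\mathsf w(x,y)$. In view of \eqref{eq:local}, it remains to show that $\E\mathcal V(\varphi)\le\mathsf v(x,y-1)$.

Let $\mathcal G$ be generated by $\mathcal R(x-1,y-1)$, the boundary variable $j(0,y)$, and the uniform variables at the vertices $(x',y)$ with $x'<x$. The latter two are independent of all rows below $y$. Therefore $i_1$ is independent of $\mathcal G$, and
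\[
\E[Z(x-1,y-1)\mid\mathcal G,\ i_1=i]=\E[Z(x-1,y-1)\mid\mathcal R(x-1,y-1)]+V_{x,y-1}(i).
\]
Both $\mathcal R$ and $j_1$ are $\mathcal G$-measurable, and $Z(x-1,y-1)=e^{\theta b(j_1)}Z$. Conditioning further on $\mathcal R$ and $j_1$, and subtracting the mean over $i$, we get
\[
e^{\theta b(j_1)}\bigl(\varphi_1+\varphi_{12}(\cdot,j_1)\bigr)=\E[V_{x,y-1}\mid\mathcal R,\,j_1].
\]
The form $N_1$ is nonnegative, hence convex, and Jensen's inequality completes the proof.
\end{proof}

\subsection{Summation over a rectangle}

Write $\|W\|_2:=(\E\|W\|^2)^{1/2}$ for a random function $W$.

\begin{proposition}\label{prop:energy}
For admissible $(\theta,\tau)$, all $m,n\ge0$, and all real $k\ge0$ we have
\[
\sum_{1\le y\le n-k}e^{\tau\chi_2(n-y)/4}\,\|W_{m,y}\|_2\le C\,\frac\theta\tau\,\exp\Bigl(\frac{Mt\tau^2}{2\theta}-\frac{\tau d}{2}-\frac{\tau\chi_2k}{4}\Bigr),
\]
where $d=d(m,n)$.
\end{proposition}
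\begin{proof}
On the bottom boundary $V_{x,0}=0$, since $Z(x-1,0)$ is $\mathcal R(x-1,0)$-measurable. On the left boundary,
\[
W_{0,y}=e^{(y-1)\Lambda_2(-\theta)}\bigl(e^{-\theta b}-e^{\Lambda_2(-\theta)}\bigr),
\]
so $\mathsf w(0,y)\le C\theta^2e^{M^2\theta^2y}\le C\theta^2e^{\tau\chi_2y/4}$.

Multiply the inequality of Lemma \ref{lem:recursion} by $e^{\tau\chi_1(x-1)-(\tau\chi_2+\delta)y}$ and sum over $1\le x\le m$, $1\le y\le n$. All interior terms cancel. Dropping the nonnegative terms on the top side, we obtain
\[
\sum_{y=1}^ne^{\tau\chi_1m-(\tau\chi_2+\delta)y}\,\mathsf w(m,y)\le\sum_{y=1}^ne^{-(\tau\chi_2+\delta)y}\,\mathsf w(0,y)\le C\,\frac{\theta^2}{\tau}.
\]
Consequently,
\[
\sum_{y=1}^ne^{\tau\chi_2(n-y)}\|W_{m,y}\|_2^2\le C\,\frac{\theta^2}{\tau}\,e^{\delta n-\tau d},\qquad\delta n=\frac{Mt\tau^2}{\theta}.
\]
The claim follows from the Cauchy-Schwarz inequality and the bound
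\[
\sum_{y\le n-k}e^{-\tau\chi_2(n-y)/2}\le C\tau^{-1}e^{-\tau\chi_2k/2}.\qedhere
\]
\end{proof}

\subsection{Exponential moments and localization}

\begin{theorem}\label{thm:moments}
For admissible $(\theta,\tau)$, all $m,n\ge0$, and all real $k\ge0$ we have
\begin{align}
\label{eq:mgf}
\Bigl|\E e^{\theta h(m,n)}-e^{m\Lambda_1(\theta)-n\Lambda_2(\theta)}\Bigr|&\le C\,\frac{\theta^2}{\tau}\,\exp\Bigl(\frac{Mt\tau^2}{2\theta}-\frac{\tau d}{2}\Bigr),\\
\label{eq:localization}
\sum_{1\le y\le n-k}\Bigl|\E\bigl[e^{\theta h(m,n)}\,b(m,y)\bigr]\Bigr|&\le C\,\frac{\theta}{\tau}\,\exp\Bigl(\frac{Mt\tau^2}{2\theta}-\frac{\tau d}{2}-\frac{\tau\chi_2k}{4}\Bigr).
\end{align}
\end{theorem}
\begin{proof}
Let $g(y):=\E Z(m,y)$. Since $Z(m,y-1)=Z(m,y)\,e^{\theta b(m,y)}$, and $j(m,y)$ is independent of $\mathcal R(m,y)$, we have
\[
g(y-1)=e^{\Lambda_2(\theta)}g(y)+\E\bigl\langle W_{m,y}\,(e^{\theta b}-1)\bigr\rangle .
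\]
The last term is at most $C\theta\|W_{m,y}\|_2$ in absolute value. Iterating from $g(0)=e^{m\Lambda_1(\theta)}$ and using $\Lambda_2\ge0$, we see that the left-hand side of \eqref{eq:mgf} is at most $C\theta\sum_y\|W_{m,y}\|_2$. Now apply Proposition \ref{prop:energy} with $k=0$.

For \eqref{eq:localization}, write $Z(m,n)=Z(m,y)\,Y$, where $Y=\exp\bigl(-\theta\sum_{y<y'\le n}b(m,y')\bigr)$. The conditional expectation of $Y$ given everything in the rows up to $y$ is $\bar Y=\E[Y\mid\mathcal R(m,y)]$. Hence
\[
\E\bigl[Z(m,n)\,b(m,y)\bigr]=\E\bigl[\bar Y\,Z(m,y)\,b(m,y)\bigr]=\E\bigl[\bar Y\,\langle W_{m,y}\,b\rangle\bigr].
\]
By Lemma \ref{lem:burke}, $\|\bar Y\|_2\le\|Y\|_2\le e^{M^2\theta^2(n-y)}\le e^{\tau\chi_2(n-y)/4}$. It remains to use the Cauchy-Schwarz inequality and Proposition \ref{prop:energy}.
\end{proof}

\section{Fluctuations of the height function}\label{sec:fluct}

\subsection{Bounds near the characteristic}

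\begin{theorem}\label{thm:uniform}
For all $M\ge1$ and $R>0$ there exists $C$ with the following property. Take any $(\epsilon,M)$-regular model, and let $t=\epsilon n\ge C$ and $|d(m,n)|\le Rt^{2/3}$. Then
\begin{equation}\label{eq:variance}
\Var h(m,n)\le Ct^{2/3},
\end{equation}
and for $1\le s\le t^{2/3}/C$ we have
\begin{equation}\label{eq:tails}
e^{-Cs^{3/2}}\le\Prob\bigl(h(m,n)\ge s\,t^{1/3}\bigr)\le Ce^{-s^{3/2}/C}.
\end{equation}
\end{theorem}

We prove \eqref{eq:tails} and \eqref{eq:variance} in the next two subsections. There we write $h=h(m,n)$, assume that $t$ is large, and allow the constants to depend on $M$ and $R$.

\subsection{Tail estimates}

\begin{proof}[Proof of \eqref{eq:tails}]
Let $\theta=\sigma t^{-1/3}$, where $1\le\sigma\le c\,t^{1/3}$, and take $\tau=4M^3\theta^2$. This pair is admissible if $c$ is small. We have
\[
m\Lambda_1(\theta)-n\Lambda_2(\theta)=\frac{d}{\chi_1}\,\Lambda_1(\theta)+\frac{n}{\chi_1}\bigl(\chi_2\Lambda_1(\theta)-\chi_1\Lambda_2(\theta)\bigr),
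\]
and $\theta^2|d|\le R\sigma^2$. So Definition \ref{def:regular} gives
\begin{equation}\label{eq:main_term}
c\,\sigma^3-C\sigma^2\le m\Lambda_1(\theta)-n\Lambda_2(\theta)\le C\sigma^3 .
\end{equation}

\medskip\noindent\textbf{Upper bound.}
By \eqref{eq:mgf} and \eqref{eq:main_term}, for some constant $C_0$,
\begin{equation}\label{eq:mgf_upper}
\E e^{\theta h}\le e^{C_0\sigma^3}.
\end{equation}
Thus $\Prob(h\ge st^{1/3})\le e^{C_0\sigma^3-\sigma s}$. It suffices to take $\sigma=\max\bigl(1,\sqrt{s/(2C_0)}\bigr)$.

\medskip\noindent\textbf{Lower bound.}
By \eqref{eq:main_term}, there are $c_0>0$ and $\sigma_0\ge1$ such that for $\sigma\ge\sigma_0$ we have $m\Lambda_1(\theta)-n\Lambda_2(\theta)\ge2c_0\sigma^3$ and $e^{c_0\sigma^3}\ge2$. Put $k=\lceil\Gamma\theta t\rceil$, where $\Gamma$ is a large constant. Since $d(m,n-k)=d+\chi_2k$, the right-hand side of \eqref{eq:mgf} at the point $(m,n-k)$ is at most $C\exp(C\sigma^3-c\,\Gamma\sigma^3)$. Fix $\Gamma$ so that this is at most $1$. Then shrink the range $\sigma\le c\,t^{1/3}$ so that $k\le n$ and \eqref{eq:mgf_upper} applies to $3\theta$.

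Let
\[
Y:=\exp\Bigl(\theta\sum_{n-k<y\le n}b(m,y)-k\Lambda_2(\theta)\Bigr).
\]
By Lemma \ref{lem:burke}, $\E Y=1$ and $\E Y^3\le e^{C\sigma^3}$. By \eqref{eq:height} and our choice of $k$,
\[
\E\bigl[e^{\theta h}Y\bigr]=e^{-k\Lambda_2(\theta)}\,\E e^{\theta h(m,n-k)}\ge e^{2c_0\sigma^3}-1 .
\]
The complement of the event $\mathcal E=\{\theta h\ge c_0\sigma^3\}$ contributes at most $e^{c_0\sigma^3}$ to the left-hand side. Therefore, by H\"older's inequality,
\[
1\le\E\bigl[e^{\theta h}Y\mathbf 1_{\mathcal E}\bigr]\le\bigl(\Prob(\mathcal E)\cdot\E e^{3\theta h}\cdot\E Y^3\bigr)^{1/3}\le\Prob(\mathcal E)^{1/3}e^{C\sigma^3}.
\]
Since $\mathcal E=\{h\ge c_0\sigma^2t^{1/3}\}$, it remains to take $\sigma=\max\bigl(\sigma_0,\sqrt{s/c_0}\bigr)$.
\end{proof}

\subsection{The variance}

The estimates above concern only one tail of $h$. To control the other one we use a variance identity together with \eqref{eq:localization}.

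\begin{proof}[Proof of \eqref{eq:variance}]
Let $S:=\sum_{y=1}^nb(m,y)$. Then $h+S=h(m,0)$ has variance $\chi_1m$, while $\Var S=\chi_2n$ by Lemma \ref{lem:burke}. Hence
\begin{equation}\label{eq:var_identity}
\Var h=d-2\,\E[hS].
\end{equation}
Put $U^2:=\Var h+t^{2/3}$, which is finite. For an integer $\nu\ge1$, let $S_\nu$ be the sum of $b(m,y)$ over those $y\in[1,n]$ for which $2^{\nu-1}t^{2/3}\le n-y<2^\nu t^{2/3}$. We claim that whenever $2^{3\nu/4}\ge4M^3$,
\begin{equation}\label{eq:block}
|\E[hS_\nu]|\le C\,2^{-\nu/8}\,U^2 .
\end{equation}

To prove this, take the admissible pair
\[
\theta=2^{-3\nu/4}\,t^{-1/3},\qquad\tau=2^{-3\nu/4}\,t^{-2/3},
\]
and set $\Upsilon:=e^{\theta h}-1-\theta h\ge0$. Since $\E S_\nu=0$,
\begin{equation}\label{eq:two_terms}
\E[hS_\nu]=\theta^{-1}\E[e^{\theta h}S_\nu]-\theta^{-1}\E[\Upsilon S_\nu].
\end{equation}
We have $t\tau^2/\theta\le1$ and $\tau|d|\le R$. So \eqref{eq:localization} with $k=2^{\nu-1}t^{2/3}$ bounds the absolute value of the first term in \eqref{eq:two_terms} by
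\[
C\,2^{3\nu/4}\,t^{2/3}\exp(-c\,2^{\nu/4})\le C\,2^{-\nu/8}\,U^2 .
\]

We turn to the second term. As $\theta\le t^{-1/3}/4$, on the event $h>0$ we have $h^2e^{2\theta h}\le Ct^{2/3}\exp(t^{-1/3}h)$. By \eqref{eq:mgf_upper} with $\sigma=1$, this gives $\E[h^2e^{2\theta h_+}]\le CU^2$. The elementary inequalities $\Upsilon\le\theta^2h^2e^{\theta h_+}$ and $\Upsilon\le\theta|h|e^{\theta h_+}$ now imply
\[
\E\Upsilon\le C\theta^2U^2,\qquad\|\Upsilon\|_2\le C\theta U .
\]
Let $z=2^{5\nu/8}t^{1/3}$. The variable $S_\nu$ is a sum of at most $2^\nu t^{2/3}$ independent bounded centered terms, so Hoeffding's bound yields
\[
\bigl\|S_\nu\mathbf 1_{|S_\nu|>z}\bigr\|_2\le C\,2^{\nu/2}\,t^{1/3}\exp(-c\,2^{\nu/4}).
\]
Splitting according to whether $|S_\nu|\le z$, we obtain
\[
\theta^{-1}\E\bigl[\Upsilon|S_\nu|\bigr]\le C\theta z\,U^2+CU\,2^{\nu/2}\,t^{1/3}\exp(-c\,2^{\nu/4})\le C\,2^{-\nu/8}\,U^2 .
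\]
This proves \eqref{eq:block}.

Choose $\nu_0$, depending only on $M$ and $R$, so large that \eqref{eq:block} applies to all $\nu>\nu_0$ and gives $\sum_{\nu>\nu_0}|\E[hS_\nu]|\le U^2/4$. The remaining part of $S$ has at most $2^{\nu_0}t^{2/3}+1$ terms, so its covariance with $h$ is at most $Ct^{1/3}U$ in absolute value. Now \eqref{eq:var_identity} gives
\[
U^2\le(R+1)\,t^{2/3}+Ct^{1/3}U+U^2/2,
\]
and therefore $U\le Ct^{1/3}$.
\end{proof}

\subsection{All directions}

\begin{theorem}\label{thm:main}
The three statements of Theorem \ref{thm:intro_main} hold for all stationary vertex weights in the sense of Definition \ref{def:weights} with $\cc\ne0$.
\end{theorem}
\begin{proof}
Replacing $|i|$ by $I-|i|$ and $|j|$ by $J-|j|$ changes the signs of $h$ and $\cc$, so we may assume that $\cc>0$. Then the model is $(1,M)$-regular, and the second statement is \eqref{eq:tails}.

Choose $m_0$ with $|d(m_0,n)|\le\chi_1$. By \eqref{eq:variance}, $\|h(m_0,n)\|_2\le Cn^{1/3}$. By Lemma \ref{lem:burke}, $h(m,n)-h(m_0,n)$ is, up to sign, a sum of $|m-m_0|$ independent copies of $a$. Its variance is $|d(m,n)|+O(1)$. This proves the third statement, and shows that
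\[
\Bigl|\,\|h(m,n)\|_2-\sqrt{|d|}\,\Bigr|\le Cn^{1/3}.
\]
The last inequality gives the upper bound in the first statement. It also gives the lower bound for $|d|\ge Rn^{2/3}$, if $R$ is large enough. For $|d|\le Rn^{2/3}$, the lower bound follows from \eqref{eq:tails} with $s=1$.
\end{proof}

\section{Lattice gases in continuous time}\label{sec:gas}

In this section we approximate a lattice gas by vertex models which are exactly stationary and uniformly regular. The approximation is modeled on the convergence of the stochastic six vertex model to ASEP \cite{Agg17}.

\subsection{Definition and result}\label{sub:gas_def}

\begin{definition}\label{def:gas}
A \emph{lattice gas} is a Markov process on $\{0,\ldots,I\}^{\mathbb Z}$ of the following form. For some fixed $\ell\ge2$, the configuration in each window of $\ell$ consecutive sites is replaced by another one with the same number of particles, at a rate depending only on the old and the new contents of the window. We assume that:
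\begin{enumerate}[label=\textbf{\arabic*.}]
\item The total rate at which a single particle moves from $x$ to $x+1$ is positive whenever $\eta_x\ge1$ and $\eta_{x+1}<I$.
\item A product measure $\mu^{\otimes\mathbb Z}$, with $\mu$ strictly positive, is invariant.
\end{enumerate}
\end{definition}

Let $\rho$ and $\chi$ be the mean and the variance of $\mu$. The exponential tilts of $\mu$ are parametrized by their means, and the flux $\Phi(\cdot)$ is the expected current across a bond under the corresponding product measure. Set $v=\Phi'(\rho)$.

Start the process from $\mu^{\otimes\mathbb Z}$. Take the initial number of particles in $(0,x]$ (for $x<0$, minus the number in $(x,0]$), and subtract the net number of particles crossing the bond $(x,x+1)$ to the right by time $t$. Let $H(x,t)$ be this quantity minus its mean $\rho x-\Phi(\rho)t$.

\begin{example}
Take $I=1$, and let a particle at $x$ jump to an empty site $x+1$ at rate $1+w(1-\eta_{x-1}-\eta_{x+2})$, where $|w|<1$. This is a model of Katz-Lebowitz-Spohn type \cite{KLS}. It preserves the Bernoulli measures, has the flux $\Phi(\rho)=\rho(1-\rho)(1+w(1-2\rho))$, and is not attractive for $w\ne0$.
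\end{example}

\begin{theorem}\label{thm:gas}
Assume that $\Phi''(\rho)\ne0$. Then the three statements of Theorem \ref{thm:intro_main} hold for $H(x,t)$, $x\in\mathbb Z$, with $n$ replaced by $t$, with $d=\chi\,(x-vt)$, and with $\sgn(\cc)$ replaced by $-\sgn\Phi''(\rho)$.
\end{theorem}

\subsection{Approximating vertex models}

The positive rates in the first condition of Definition \ref{def:gas} take finitely many values, so they are bounded below by some $c_*>0$. After enlarging $\ell$, we may split the generator into two parts. One is of the form described in the definition. The other performs each possible jump to the right at rate $c_*$, and its windows have length two.

Group the sites into blocks of length $\ell$, with states $\sigma_k\in\mathcal S:=\{0,\ldots,I\}^\ell$. For a pair of neighboring blocks, keep all transitions whose windows lie in their union, and halve the rates of those whose windows lie in a single block. This defines rates $q(\sigma,\sigma')$ on $\mathcal S^2$. The full generator is the sum of the translates of the two-block generator $\mathcal L_0$ with these rates. Using jumps to the right, any $\sigma\in\mathcal S^2$ can be brought to the configuration in which all particles are packed to the right. So the undirected graph of $q$ connects all pairs with the same number of particles.

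Let $p=\mu^{\otimes\ell}$ and $\pi=p\otimes p$, and define
\[
\gamma(\sigma):=\sum_{\sigma'}\Bigl(\frac{\pi(\sigma')}{\pi(\sigma)}\,q(\sigma',\sigma)-q(\sigma,\sigma')\Bigr),
\]
so that $\E_\pi[\mathcal L_0\psi]=\E_\pi[\gamma\psi]$ for all $\psi$.

\begin{lemma}\label{lem:gradient}
We have $\gamma(\sigma_1,\sigma_2)=g(\sigma_1)-g(\sigma_2)$ for some function $g$ with mean zero under $p$.
\end{lemma}
\begin{proof}
The function $\gamma$ has mean zero. Decompose it as in \eqref{eq:hoeffding}. Invariance means that $\sum_k\E[\gamma(\sigma_k,\sigma_{k+1})\psi]=0$ for all local $\psi$. The choice $\psi=\gamma_{12}(\sigma_0,\sigma_1)$ gives $\gamma_{12}=0$. Functions $\psi$ of a single block then give $\gamma_1+\gamma_2=0$.
\end{proof}

For small $\epsilon>0$ define a vertex model as follows. Take $\mathcal A=\mathcal B=\mathcal S$, let $|\cdot|$ be the number of particles, keep $p$ as above, and set $r=(1-\epsilon g)\,p$. Read the input $(i_1,j_1)$ as the pair of blocks $\sigma=(j_1,i_1)$. Replace $\sigma$ by $\sigma'\ne\sigma$ with probability
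\[
\frac{\epsilon\,q(\sigma,\sigma')}{1-\epsilon g(\sigma_1)},
\]
and keep it otherwise. The resulting pair is the output $(i_2,j_2)$.

If the input has law $p\otimes r$, then by Lemma \ref{lem:gradient} the output has law
\[
\pi(\sigma)\bigl(1-\epsilon g(\sigma_1)+\epsilon\gamma(\sigma)\bigr)=\pi(\sigma)\bigl(1-\epsilon g(\sigma_2)\bigr).
\]
Thus \eqref{eq:stationarity} holds exactly. Inputs joined by a transition of $q$ are adjacent, so Definition \ref{def:weights} is satisfied.

Let $\E_\lambda$ refer to the product measure tilted by $e^{\lambda|\cdot|}$, and let $\rho_\lambda$ be its density per site. Since the tilt is conserved by $\mathcal L_0$,
\[
\Phi(\rho_\lambda)=\E_\lambda\bigl[\mathcal L_0|\sigma_2|\bigr]=\E_\lambda\bigl[\gamma\,|\sigma_2|\bigr]=-\partial_\lambda\E_\lambda g .
\]
The logarithmic moment generating functions of $|\cdot|$ under $r$ and $p$ differ by $\log(1-\epsilon\E_\lambda g)$. The $\lambda$-derivative of this difference is $\epsilon\Phi(\rho_\lambda)+O(\epsilon^2)$, and $\partial_\lambda\rho_\lambda=\chi_1/\ell=\chi$ at $\lambda=0$. Hence the means of $|\cdot|$ under $r$ and $p$ differ by $\epsilon\Phi(\rho)+O(\epsilon^2)$, and
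\begin{equation}\label{eq:eps_expansion}
\chi_2=\chi_1+\epsilon\chi v+O(\epsilon^2),\qquad\cc=-\epsilon\,\chi_1\chi^2\,\Phi''(\rho)+O(\epsilon^2).
\end{equation}
If $\Phi''(\rho)>0$, we count holes instead of particles in the vertex model, which changes the signs of $h$ and $\cc$. So we assume from now on that $\Phi''(\rho)<0$.

\begin{proposition}\label{prop:uniform_regular}
There exists $M$ such that this vertex model is $(\epsilon,M)$-regular for all small $\epsilon$.
\end{proposition}
\begin{proof}
The first condition of Definition \ref{def:regular} is clear. The function $\chi_2\Lambda_1(\theta)-\chi_1\Lambda_2(\theta)$ is analytic in $(\epsilon,\theta)$, vanishes at $\epsilon=0$, and begins with $\cc\,\theta^3/6$. So the second condition follows from \eqref{eq:eps_expansion}.

For the third condition we repeat the proof of Proposition \ref{prop:local}, with $A$ replaced by $\epsilon A$ in \eqref{eq:N}. All forms live on the fixed space of functions on $\mathcal S^2$ modulo constants. The conserved subspace and the class of $a+b$ in this space do not depend on $\epsilon$. At $\epsilon=0$ we have $r=p$ and $N_1=N_2$, and $T$ exchanges the two arguments. Then $\varphi_1'=\varphi_2$ and $\mathcal W(\varphi')=\mathcal V(\varphi)$, so $Q$ vanishes identically. Consequently, $Q/\epsilon$ is analytic in $(\epsilon,\theta,\tau)$ near the origin, and \eqref{eq:expansion} becomes
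\[
\frac Q\epsilon=\frac{Q_0}{\epsilon}+\theta\Bigl(\frac{\mathcal K}{\epsilon}+A\mathcal P\Bigr)+\frac{Q_2}{\epsilon},
\]
where the coefficients of $Q_2/\epsilon$ are $O(\tau)$ uniformly in $\epsilon$.

Step 2 holds for every $\epsilon$. By Step 4, the Taylor coefficients of $1,\theta,\theta^2,\tau$ in $Q(a+b)$ vanish for every $\epsilon$. Therefore $Q_2(a+b)/\epsilon=O(\theta\tau)$ uniformly in $\epsilon$.

As $\epsilon\to0$, the nonnegative form $Q_0/\epsilon$ converges to
\[
\sum_{\sigma,\sigma'}\pi(\sigma)\,q(\sigma,\sigma')\bigl(\varphi(\sigma')-\varphi(\sigma)\bigr)^2,
\]
whose kernel again consists of the conserved functions. The formula for $\mathcal P$ on conserved functions holds at $\epsilon=0$ as well. By \eqref{eq:curvature} and \eqref{eq:eps_expansion}, $\mathcal K((a+b)^2)/\epsilon$ has a positive limit. So Step 3 applies to the limiting forms. It produces $A$ and $B$ such that $BQ_0/\epsilon+\mathcal K/\epsilon+A\mathcal P$ is positive definite on the quotient at $\epsilon=0$, and hence uniformly for small $\epsilon$. Step 5, applied to $Q/\epsilon$, now gives $Q\ge-C\epsilon\,\tau^2\theta^{-1}\,\mathcal V$ with $C$ independent of $\epsilon$. This is the required inequality.
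\end{proof}

\subsection{Passage to the limit}

\begin{lemma}\label{lem:limit}
Fix $t>0$ and $k\in\mathbb Z$, and let $n=\lfloor t/\epsilon\rfloor$ and $m=n+k$. As $\epsilon\to0$, we have $d(m,n)\to\chi\,(k\ell-vt)$, and $h(m,n)$ converges in distribution to $H(k\ell,t)$.
\end{lemma}
\begin{proof}
The first claim follows from \eqref{eq:eps_expansion}. For the second, view $i(x,y)$ as a state of the block $x-y$, and $j(x,y)$ as a state of the block $x-y+1$. Then the vertex $(x,y)$ updates the pair of blocks $(x-y,x-y+1)$, and we assign to this update the time $\epsilon(x+y)/2$. Each fixed pair is updated once every $\epsilon$ units of time, starting at a time $O(\epsilon)$. The boundary variables form an initial configuration of independent blocks, with laws $p$ or $r$, and $r\to p$.

By \eqref{eq:height}, $h(x,y)-h(x-1,y-1)=a(x,y)-b(x-1,y)$. Up to centering, this is the number of particles gained by the left block in the update. So $h(m,n)$ is given by the same combination of the initial configuration and the current as $H(k\ell,t)$. The centering constants converge to $\rho k\ell-\Phi(\rho)t$.

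It remains to compare the two dynamics. Fix $q_*>2\max_\sigma\sum_{\sigma'}q(\sigma,\sigma')$. Declare each update active with probability $q_*\epsilon$, independently of everything else. Let an active update take $\sigma$ to $\sigma'$ with probability $q(\sigma,\sigma')/\bigl(q_*(1-\epsilon g(\sigma_1))\bigr)$. The lattice gas has the same construction with Poisson clocks of rate $q_*$ and with $\epsilon=0$ in the jump probabilities.

In both systems, each pair of neighboring blocks has no active update before time $t+1$ with probability bounded below uniformly in $\epsilon$, independently of the other pairs. Such pairs cut the line into noninteracting pieces. Hence, outside an event of arbitrarily small probability, only a fixed finite set of blocks is relevant. On a finite set of blocks the active times converge to Poisson processes, and the initial law and the jump probabilities converge as well. This proves the lemma.
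\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gas}]
By Proposition \ref{prop:uniform_regular}, the constants in Theorem \ref{thm:uniform} do not depend on $\epsilon$. Use Lemma \ref{lem:limit}, together with Fatou's lemma for the second moment and the portmanteau theorem for the tails. After a change of constants, \eqref{eq:variance} and \eqref{eq:tails} hold for $H(x,t)$ when $x\in\ell\mathbb Z$ and $|x-vt|\le Rt^{2/3}$.

For $x'<x$, the difference $H(x,t)-H(x',t)$ is the sum of $x-x'$ independent centered variables with variance $\chi$, each bounded by $I$. This removes the restriction $x\in\ell\mathbb Z$. The remaining statements follow exactly as in the proof of Theorem \ref{thm:main}.
\end{proof}

\end{document}
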